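\documentclass[journal,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{defn}{Definition}
\newtheorem{example}{Example}
\def\Z{{\mathbb{Z}}}
\def\f{{\mathbb{F}}}
\def\T{{\mathcal{T}}}
\DeclareMathOperator{\sgn}{sgn}
\begin{document}
\title{Orthogonal Designs of Every Type with a Bounded Number of Zeros per Row}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An orthogonal design of type $(s_1,\dots,s_u)$ has order at least $s_1+\dots+s_u$, and the basic existence problem is to decide which types occur in which orders. For one variable this is the subject of the weighing matrix conjecture of Seberry (1972). Seberry (J. Combin. Theory Ser. A, 1976) constructed all types with two variables in orders $2^t$ and $3\cdot2^{t+2}$. Ghaderpour and Kharaghani (Australas. J. Combin., 2014) realized any type without zeros after multiplying it by a power of two that depends on the type. In this paper, the existence problem is solved up to a constant that depends only on the number of variables. For every $u$ there is a power of two $C_u$ such that a design of order $n$ and type $(s_1,\dots,s_u)$ exists whenever $C_u$ divides $n$ and $s_1+\dots+s_u\le n-C_u$. The construction substitutes blocks into square complex orthogonal designs to obtain twelve designs with complementary zero patterns, and then removes the zeros by multiplying with blocks of bounded size. It determines the minimum order of every type up to an additive constant. In particular, in all orders divisible by one fixed power of two, the weighing matrix conjecture holds for all but a bounded number of weights.
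\end{abstract}

\section{Introduction}
\label{sec1}
Orthogonal designs in which a variable may occur several times in a row are needed in at least three settings.
\begin{enumerate}
\item Designs in one variable are the weighing matrices of statistics~\cite{GeS}.
\item Designs in several variables are the arrays into which blocks are substituted to construct Hadamard matrices~\cite{Seb76}.
\item In space-time coding, repeating a variable can lower the delay and the number of zero entries of a code~\cite{DaR}.
\end{enumerate}

\begin{defn}
An \emph{orthogonal design} $OD(n;s_1,\dots,s_u)$ is an $n\times n$ matrix $X$ with entries $0,\pm y_1,\dots,\pm y_u$, in real variables $y_l$, such that $XX^\T=(\sum_l s_ly_l^2)I_n$. The tuple $(s_1,\dots,s_u)$ is its \emph{type}. Setting $y_1=1$ in an $OD(n;k)$ gives a \emph{weighing matrix} $W(n,k)$.
\end{defn}

Every row of such a design has $n-\sum s_l$ zeros. The existence problem asks for the orders in which a given type occurs, and it is hardest when the zeros are few. For $u=1$, the \emph{weighing matrix conjecture}~\cite{Seb72,GeS} asserts that a $W(n,k)$ exists whenever $4\mid n$ and $k\le n$. The following theorem collects the earlier results closest to ours. In it, $\rho$ is the Hurwitz--Radon function: $\rho(n)=8c+2^d$ if $n$ is an odd multiple of $2^{4c+d}$, $0\le d\le3$.

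\begin{theorem}[\cite{GeS,Rob,Seb76,GhK}]
\label{known}
(i) An $OD(n;s_1,\dots,s_u)$ with all $s_l>0$ has $u\le\rho(n)$.

(ii) There is no $OD(n;1,1,1,1,1,n-5)$ for $n>40$.

(iii) An $OD(n;a,b)$ exists for all $a+b\le n$ if $n=2^t$ or $n=3\cdot2^{t+2}$, $t\ge1$.

(iv) For each type $(s_1,\dots,s_u)$, an $OD(2^t\sum s_l;2^ts_1,\dots,2^ts_u)$ exists once $t$ is large enough in terms of the type.
\end{theorem}

Part (iii) restricts the odd part of the order, while part (iv) changes the type and needs an unbounded power of two. The same feature is present in the asymptotic theorems for Hadamard matrices of order $2^tq$, $q$ odd. There $t$ is proportional to $\log q$, with constants due to Seberry~\cite{Seb76}, Craigen~\cite{Cra}, and Du and Jiang~\cite{DuJ}, among others; see the recent survey~\cite{EKLO}. For rectangular sign matrices, $n-O(n^{3/4})$ orthogonal rows of length $n$ have now been obtained for every $n$ divisible by four~\cite{Asy}. For square weighing matrices, we know of no earlier theorem that gives the weights up to $n-o(n)$ throughout an arithmetic progression of orders.

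In this paper, we prove that for each $u$ there is a power of two $C_u$ such that
\begin{equation}
\label{claim}
C_u\mid n\ \text{ and }\ s_1+\dots+s_u\le n-C_u
\quad\Longrightarrow\quad
\text{an }OD(n;s_1,\dots,s_u)\text{ exists.}
\end{equation}
No arithmetic condition is placed on the $s_l$ or on the odd part of $n$. By Theorem~\ref{known}(i) and (ii), neither appearance of the constant can be removed in general. Table~\ref{comp} compares the three constructions.

\begin{table}[h]
\caption{Existence theorems for orthogonal designs with few zeros}
\label{comp}
\centering
\begin{tabular}{l||l|l|l}
Construction & Variables & Orders & Types\\ \hline\hline
Seberry~\cite{Seb76} & $2$ & $2^t$, $3\cdot2^{t+2}$ & all\\ \hline
Ghaderpour--Kharaghani~\cite{GhK} & any $u$ & $2^t\sum s_l$, $t\ge t_0(s_1,\dots,s_u)$ & $(2^ts_1,\dots,2^ts_u)$\\ \hline
This paper & any $u$ & all multiples of $C_u$ & all with sum at most $n-C_u$\\ \hline
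\end{tabular}
\end{table}

The method shares several operations with the low-delay codes of Das and Rajan~\cite{DaR}. They allow a variable to repeat, substitute blocks for the variables of a design, and use Hurwitz--Radon signs to cancel the cross terms. They then observe that their zeros lie in complementary positions, so that multiplication by a fixed small orthogonal matrix removes them. We apply these operations to designs of three different orders at once. The orders are chosen so that a fixed weighted sum of them can be prescribed, and this is what frees the odd part of $n$.

Three ideas are borrowed from other work. The symmetric placement of Golay sequences in Lemma~\ref{arrays} follows Craigen~\cite{Cra}. Combining orthogonal matrices of equal weight and slightly different orders goes back to Miyamoto~\cite{Miy}. The indexing in Lemma~\ref{remove} is a symmetric form of a protocol of Feige, Kilian and Naor~\cite{FKN}.

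Section~\ref{sec2} contains the construction and the main result, Theorem~\ref{main}. Section~\ref{sec3} shows that the orders obtained are minimal up to an additive constant. Section~\ref{sec4} treats weighing matrices, and Section~\ref{sec5} states what remains open. One lemma on primes is proved in the Appendix.

\section{A Construction of Orthogonal Designs of Every Type}
\label{sec2}
The construction has five steps.\\
STEP 1: Polynomial matrices whose coefficients have no zero entry (Subsection~\ref{step1}).\\
STEP 2: Complex designs with a prescribed pattern on a group (Subsection~\ref{step2}).\\
STEP 3: Twelve designs of one type with complementary patterns (Subsection~\ref{step3}).\\
STEP 4: Removal of the zeros from their direct sum (Subsection~\ref{step4}).\\
STEP 5: Passage to real designs of arbitrary type (Subsection~\ref{step5}).

\subsection{Mathematical Preliminaries}
We write $Z_l=\{0,\dots,l-1\}$, and $\Z_l$ for the cyclic group on this set. Intervals consist of integers, and $J$ is an all-ones matrix. A star denotes the conjugate transpose, with $z^*=z^{-1}$ for the indeterminate of a Laurent polynomial or for a group element. A \emph{Hadamard order} is an $n$ for which a $W(n,n)$, that is, a Hadamard matrix, exists. Products of Hadamard orders are Hadamard orders. When $n$ is a power of two, $H_n$ is the symmetric Sylvester--Hadamard matrix.

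\begin{defn}
A \emph{complex design} of type $(w_0,\dots,w_u)$, $w_l\ge0$, is a square matrix $X$ with entries $0,\pm x_l,\pm x_l^*$ such that $XX^*=(\sum_lw_l|x_l|^2)I$ for all complex values of the $x_l$. It is \emph{Hermitian} if $X^*=X$. The \emph{pattern} of a matrix is obtained by replacing its non-zero entries by $1$.
\end{defn}
A Hermitian complex design has zero diagonal. We use the standard square designs
\begin{equation}
\label{cod}
\mathcal C_1=(x_1),\qquad
\mathcal C_{k+1}=\begin{bmatrix}\mathcal C_k&-x_{k+1}^*I\\ x_{k+1}I&\mathcal C_k^*\end{bmatrix}.
\end{equation}
The design $\mathcal C_4$ is the basic $8\times8$ block of~\cite{DaR}.

\begin{lemma}
\label{subst}
The matrix $\mathcal C_k$ has order $2^{k-1}$, and each variable occurs, up to sign and conjugation, once in every row and column. If the square matrices $X_1,X_1^*,\dots,X_k,X_k^*$ commute pairwise, then $Y=\mathcal C_k(X_1,\dots,X_k)$ satisfies $YY^*=Y^*Y=I\otimes\sum_iX_iX_i^*$.
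\end{lemma}
\begin{IEEEproof}
Use induction on $k$ in \eqref{cod}. The off-diagonal blocks of both products vanish by commutativity.
\end{IEEEproof}

The following published facts are needed.
\begin{itemize}
\item[(F1)] If $b$ is a power of two, there is a \emph{Golay pair} of length $b$: polynomials $f,g$ of degree $b-1$ with coefficients $\pm1$ and $ff^*+gg^*=2b$~\cite{GeS}.
\item[(F2)] For odd $a$, the number $4a^4$ is a Hadamard order~\cite{MuX}. So is $4(b+1)$ when $b$ is a power of two, by the Goethals--Seidel array~\cite{GeS} applied to $f\pm z^b$, $g\pm z^b$.
\item[(F3)] Call $p$ a \emph{Turyn number} if $p=1$, or if $p$ is odd and $2p-1$ is prime. For such $p$ there are four circulant $\pm1$ matrices $A_i$ of order $p$ with $\sum A_iA_i^\T=4pI$~\cite{Tur}.
\item[(F4)] There is an absolute constant $c_0$ with the following property. For each $\eta>0$ and all sufficiently large $v$, every positive integer $a\le v$ is a sum of at most $c_0$ fourth powers of positive integers having no prime factor above $v^\eta$. For large $a$ this is Waring's problem with small prime factors~\cite{Har,DrS}, and for bounded $a$ it is the ordinary Waring theorem.
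\end{itemize}

Put $\sigma(a)=\sum_{\ell\mid a}(\log\ell)^2/\ell$, the sum being over primes $\ell$. The next lemma is proved in the Appendix.

\begin{lemma}
\label{turyn}
There is an absolute constant $\delta>0$ such that, for each $\eta>0$, the following holds with some $\tau=\tau(\eta)$. If $\sigma(a)\le\delta$, then every integer $w\ge0$ is a sum of at most $\tau$ Turyn numbers whose product $b$ satisfies $\gcd(a,b)=1$ and $\sigma(b)\le\eta$.
\end{lemma}

\subsection{STEP 1: Polynomial matrices with no zero coefficient}
\label{step1}
For $s\in\Z^2$ write $z^s=z_1^{s_1}z_2^{s_2}$. We regard $\Z$ as the first axis of $\Z^2$.

\begin{defn}
Let $S\subset\Z^2$ be finite. An \emph{$(L,K,S)$-array} is a matrix $U=\sum_{s\in S}U_sz^s$, with rows and columns indexed by $Z_L\times Z_K$, such that $UU^*=L|S|I$ and each row of each $U_s$ has exactly one non-zero entry, equal to $\pm1$, in each of the $L$ sets of columns $\{l\}\times Z_K$.
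\end{defn}

\begin{lemma}
\label{arrays}
(i) An $(L,K,S)$-array and an $(L,K',S)$-array give an $(L,K+K',S)$-array.

(ii) An $(L,K,S)$-array and an $(L',K,S')$-array give an $(LL',K,S+S')$-array, provided that $|S+S'|=|S||S'|$.

(iii) A $(4,K,Z_b)$-array exists if $b$ is a power of two, and also if $b$ is an odd fourth power and $K\ge8b^5$.
\end{lemma}
\begin{IEEEproof}
For (i), take the direct sum. For (ii), let the first array act on the first and third coordinates of $Z_L\times Z_{L'}\times Z_K$, let the second act on the second and third, and multiply them.

We prove (iii). If $b$ is a power of two, take a Golay pair of length $b$. Then
\[
\begin{bmatrix}f&g\\-z^{b-1}g^*&z^{b-1}f^*\end{bmatrix}\otimes H_2
\]
is a $(4,1,Z_b)$-array, and (i) gives every $K$.

Let $b$ be an odd fourth power. Index the columns of a Hadamard matrix of order $4b$ by $Z_4\times Z_b$, and multiply column $(l,k)$ by $z^k$. This gives $K=b$.

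A second value of $K$ is obtained as follows. Split $[1,(b-1)/2]$ into $e$ intervals whose lengths are distinct powers of two, so that $2^e\le b$. Let $P_0,\dots,P_3$ be the permutation matrices of the translations of $\f_2^2$. For each interval take a Golay pair $f,g$, shifted so that its exponents fill the interval, and form
\[
(f+f^*)P_0,\quad(f-f^*)P_1,\quad(g+g^*)P_2,\quad(g-g^*)P_3.
\]
Substitute these $4e$ matrices, together with $P_0,\dots,P_3$, into $\mathcal C_{4e+4}$. By Lemma~\ref{subst}, the result satisfies $UU^*=(8\cdot\frac{b-1}2+4)I=4bI$. Each exponent $s$ with $|s|\le(b-1)/2$ occurs in exactly four of the substituted matrices, once with each $P_i$, and starring a matrix does not change this. Hence $z^{(b-1)/2}U$ is a $(4,K,Z_b)$-array with $K=2^{4e+3}\le8b^4$.

The two values of $K$ are coprime. Every $K\ge8b^5$ is therefore a non-negative integer combination of them, and (i) applies.
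\end{IEEEproof}

\begin{lemma}
\label{full}
Let $0<\epsilon<1$, and let $L$ be a sufficiently large power of two in terms of $\epsilon$. For all sufficiently large $v$, let $K\ge v^\epsilon$ be a Hadamard order. Then each rectangle $Z_a\times Z_b$ with $a,b\le v$ can be partitioned into at most $c_0^2$ sets $S$, for each of which there is a matrix $V=\sum_{s\in S}V_sz^s$ of order $LK$ such that $VV^*=LK|S|I$ and all entries of all $V_s$ are $\pm1$.
\end{lemma}
\begin{IEEEproof}
Put $y=v^{\epsilon/50}$. By (F4), the rectangle splits into at most $c_0^2$ rectangles $S$ whose sides are fourth powers with no prime factor above $y$. Grouping primes greedily, write a side as $b_1\cdots b_k$, where $k$ depends only on $\epsilon$, $b_1$ is a power of two, and every other $b_i$ is the fourth power of an odd number at most $y^2$.

Since $8y^{40}\le K$, Lemma~\ref{arrays}(iii) applies to every $b_i$. We have $Z_{b_1\cdots b_k}=Z_{b_1}+b_1Z_{b_2}+b_1b_2Z_{b_3}+\cdots$. Replacing $z$ by suitable powers of $z_1$ or $z_2$, multiplying by Lemma~\ref{arrays}(ii), and shifting, we obtain a $(4^{2k},K,S)$-array. A tensor product with a Sylvester matrix makes it an $(L,K,S)$-array. Post-multiply it by $I_L\otimes H$, where $H$ is a Hadamard matrix of order $K$.
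\end{IEEEproof}
The number $c_0^2$ of pieces does not depend on $\epsilon$. This will allow $\epsilon$ to be chosen last.

\subsection{STEP 2: Complex designs with a prescribed pattern}
\label{step2}
Let $G$ be a finite abelian group. For $S\subseteq G$, let $[S]$ be the $0,1$ matrix on $G$ whose $(x,y)$ entry is $1$ exactly when $y-x\in S$. Elements of the group ring are identified with matrices in the same way.

\begin{defn}
A \emph{box} is a set $\{g_0+ig_1+jg_2:i\in Z_a,\ j\in Z_b\}$ of $ab$ distinct elements. For a subgroup $W$, a \emph{$W$-box} is the inverse image of a box of $G/W$. A \emph{half} of a group of odd order is a set $T$ such that $T$, $-T$ and $\{0\}$ partition the group. A set $S$ is \emph{$\nu$-complementary} if there are group ring elements $f_1,\dots,f_\nu$, each with support $S$ and coefficients $\pm1$, such that $\sum f_if_i^*=\nu|S|$.
\end{defn}

\begin{lemma}
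\label{half}
For each $r$ there is a power of two $\nu$ with the following property. Let $W\le G$ be cyclic of order $F^r$, where $F=2^j+1$, $j\ge1$. Then $W$ has a half $T$ such that $A$, $A+T$ and $A-T$ are $\nu$-complementary for every cyclic subgroup $A$ whose order is a Turyn number coprime to $F$.
\end{lemma}
\begin{IEEEproof}
A family $f_i$ can be repeated, so $\nu$ can be doubled. The property is preserved by translation and negation. A disjoint union of two $\nu$-complementary sets is $2\nu$-complementary, by means of $f_i\pm f_i'$. A sumset with unique representation is $\nu^2$-complementary, by means of $f_if_k'$.

Progressions of length $2^j$, $2^{j-1}$ or $1$ are $2$-complementary by (F1). So progressions of length $F$ are $4$-complementary, as is $A$ by (F3). In $\Z_{F^r}$ take
\[
T=\bigcup_{k=0}^{r-1}\bigl(F^k[1,2^{j-1}]+F^{k+1}Z_F+\dots+F^{r-1}Z_F\bigr).
\]
These are the residues whose lowest non-zero digit in base $F$ is at most $(F-1)/2$, so $T$ is a half. The number of operations needed to build $A\pm T$ is bounded in terms of $r$.
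\end{IEEEproof}

Consider a matrix partitioned into blocks of size $|G|\times|G|$. A \emph{layer} is a collection of blocks whose patterns are pairwise disjoint, and the pattern of the layer is their sum. Its \emph{mirror} consists of the blocks in the transposed places.

\begin{theorem}
\label{pattern}
Fix $h$, a power of two $\nu$, and $0<\epsilon<1$, and put $r=hc_0^2$. There are powers of two $\kappa,\mu$ such that the following holds for all sufficiently large $v$.

Let $|G|\le v$, and let $W,A\le G$ satisfy $W\cap A=0$ and $|W|=F^r$, where $F=2^j+1\ge v^\epsilon$. Take a list of at most $h$ sets, each a $W$-box or a $\nu$-complementary subset of $A$. Assign a variable to each set, and let $w_l$ be the total size of the sets assigned to $x_l$.

Then there is a Hermitian complex design
$\left[\begin{smallmatrix}0&X_0\\X_0^*&0\end{smallmatrix}\right]$
of order $\kappa|G|$ and type $(\mu w_l)$ in which each set $S$ of the list has $g=\kappa\mu/2$ layers with pattern $[S]$. These layers and their mirrors partition the non-zero blocks.
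\end{theorem}
\begin{IEEEproof}
Apply Lemma~\ref{full} to the boxes, with $K=4F$ and with $L$ divisible by $\nu$. Replace $z_1,z_2$ by the generators of each box and multiply by its base point. With $Q=4LF$, this gives at most $r$ pieces $S_k\subseteq G/W$ and matrices $V_k$ of order $Q$ over the group ring of $G/W$. Pad with zero matrices to obtain exactly $r$. Let $\xi_k$ be the variable assigned to the box containing $S_k$.

Let $V_k$ act on the $k$th coordinate of the index set $\Z_Q^r$. These matrices and their adjoints commute. Let $\Phi$ be the matrix on $\Z_Q^r$ that has a Hadamard block of order $Q^{r-1}$ on each level set of the coordinate sum and is zero elsewhere. Put $\mu=(4L)^r$ and
\[
X_1=\mathcal C_r(\xi_1V_1,\dots,\xi_rV_r)\,(I\otimes\Phi).
\]
Then $X_1X_1^*=(Q^r\sum_k|S_k||\xi_k|^2)I$, where $Q^r=\mu|W|$.

Each row of a coefficient of $V_k$ or $V_k^*$ is supported on a line in the $k$th direction. Such a line meets each level set once. Hence the coefficients of $V_k\Phi$ on $S_k$, and those of $V_k^*\Phi$ on $-S_k$, have all their entries equal to $\pm1$.

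For each complementary set in the list, repeat its family to obtain $\mu$ elements $f$, project them to $G/W$, and form the scalar matrices $\xi fI$, where $\xi$ is the variable of the set. Substitute $X_1$ and all these scalar matrices, padded with zeros, into $\mathcal C_{1+h\mu}$, and call the result $X_0$. Lemma~\ref{subst} gives
\[
X_0X_0^*=X_0^*X_0=\Bigl(\mu\sum_lw_l|x_l|^2\Bigr)I.
\]

Identify $\Z_Q^r$ with $Z_\mu\times W$ as a set. Since $A\cap W=0$, there is a system of representatives for $G/W$ that is a union of cosets of $A$. Use it to identify $W\times G/W$ with $G$. Then $X_0$ has $\kappa/2=2^{h\mu+r-1}\mu$ block rows. Let $S$ be a complementary set of the list or the inverse image of a piece. In each block row, $S$ contributes $\mu$ blocks, each with pattern $[S]$ or $[S]^\T$. In the doubled matrix, choose from each such block and its mirror one that has pattern $[S]$. This gives $g$ blocks. A layer for a $W$-box consists of one chosen block for each of its pieces.
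\end{IEEEproof}

\subsection{STEP 3: Twelve designs with complementary patterns}
\label{step3}
Fix $u$. Let $v$ be even and sufficiently large, and let
\[
w_0+\dots+w_u=v-1,\qquad w_0\ge w_l\ge0\ \text{ for all }l.
\]
Take $\tau$ from Lemma~\ref{turyn} with $\eta=\delta/(24(u+1))$, and fix a power of two $\Omega\ge\tau(u+1)+8$. Put
\[
(\omega_1,\omega_2,\omega_3)=(\Omega-2,1,1),\qquad h=40\Omega,\qquad r=hc_0^2,
\]
and take $\nu$ from Lemma~\ref{half}. In this step, $\{i,j,k\}=\{1,2,3\}$.

\subsubsection*{The moduli}
Take the first six Fermat numbers $2^{2^l}+1$ that are at least $v^\epsilon$. They are pairwise coprime and at most $v^{64\epsilon}$. The $l$th Fermat number has at most $2^l$ prime factors, all congruent to $1$ modulo $2^{l+1}$, so its value of $\sigma$ is $O(l^3/2^l)$. For large $v$, their product therefore has $\sigma\le\delta/2$ and is coprime to $2\omega_1$. Denote their $r$th powers by
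\[
D_{12},\ D_{13},\ D_{23},\ E_1,\ E_2,\ E_3,\qquad\text{and put }D_{ji}=D_{ij}.
\]

For each ordered pair $(i,j)$, write $D=D_{ij}$ and $E=E_i$, and choose two lists $\mathcal P,\mathcal P'$ of Turyn numbers, each number being marked with a variable. For $l\ge1$, the numbers marked $x_l$ sum to the least non-negative residue of $w_l$ modulo $D$ in $\mathcal P$, and modulo $E$ in $\mathcal P'$. The numbers marked $x_0$ sum to the least non-negative integers that give
\begin{equation}
\label{PP}
P:=E\Bigl(1+\sum_{p\in\mathcal P}p\Bigr)\equiv v\pmod D,\qquad
P':=D\Bigl(1+\sum_{p\in\mathcal P'}p\Bigr)\equiv v\pmod E.
\end{equation}
This requires $12(u+1)$ decompositions. Make them one after another by Lemma~\ref{turyn}, taking for $a$ the product of the six moduli and all Turyn numbers already chosen. The choice of $\eta$ keeps $\sigma(a)\le\delta$. Thus the Turyn numbers are coprime to the six moduli, and numbers from different lists are coprime.

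Let $M$ be twice the product of the six moduli and all the Turyn numbers. Then $M\le2v^{64r\epsilon(6+12\Omega)}$. Fix $\epsilon$ so small that $M\le v^{1/2}$ for large $v$.

\subsubsection*{The three orders}
We choose odd integers $N_1>N_2>N_3$ such that
\begin{itemize}
\item[(N1)] $\omega_1N_1+\omega_2N_2+\omega_3N_3=v$;
\item[(N2)] $N_i$ is divisible by $D_{ij}D_{ik}E_i$ and by the product $\Pi_i$ of the Turyn numbers of the pairs $(i,j)$ and $(i,k)$;
\item[(N3)] $2\omega_jN_j\equiv v\pmod{E_i}$ whenever $j\ne i$;
\item[(N4)] $N_i=v/\Omega+O(M)$ and $N_1-N_2\le N_2-N_3$.
\end{itemize}
First solve (N1)--(N3) modulo $M$, using the Chinese remainder theorem. Modulo $2$, take all three numbers to be $1$. Modulo $D_{ij}$, take $N_i=N_j=0$ and $N_k=v/\omega_k$. Modulo $E_i$, take $N_i=0$ and use (N3). Modulo $\Pi_i$, let one of $N_2,N_3$ other than $N_i$ be $v$, and let the other two numbers be $0$.

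Now choose $N_1\in v/\Omega+[M,2M)$ and $N_2\in v/\Omega+[0,M)$, these two intervals being real, with the prescribed residues, and define $N_3$ by (N1). Then $0<N_1-N_2<2M$ and $N_2-N_3\ge\omega_1M$, so (N4) holds.

\subsubsection*{The two designs of a pair}
Fix $(i,j)$, and write $N=N_i$, $D=D_{ij}$, $E=E_i$. Let $G=\Z_D\times\Z_{N/D}$, identified with $Z_N$ by $(a,b)\mapsto a+Db$. Let $W$ be the first factor, let $A(d)$ be the subgroup of order $d$ of the second factor, and put $W'=A(E)$. Define
\begin{align*}
\zeta&=v-\Omega N-4\omega_j(N_j-N)-P+P',\\
\theta&=2\omega_k(N_k-N)-2\omega_j(N_j-N).
\end{align*}
By \eqref{PP}, (N2) and (N3), we have $\zeta\equiv v-v=0\pmod D$, $\zeta\equiv v-2v+v=0\pmod E$, and $E\mid\theta$. Both $\zeta$ and $\theta$ are $O(M)$. Hence the sets
\begin{align*}
B_{ij}&=W+\{(0,b):0\le b<|N_j-N|/D\},\\
Y&=W+W'+\{(0,b):0\le b<|\zeta|/(DE)\},\\
\Theta&=W'+\{(0,D_{ik}b):0\le b<|\theta|/E\}
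\end{align*}
have sizes $|N_j-N|$, $|\zeta|$ and $|\theta|$ for large $v$. Consider the formal sums of sets
\begin{align}
\Sigma&=\Omega G+4\omega_j\sgn(N_j-N)B_{ij}+\sgn(\zeta)Y+\Delta,\label{sumA}\\
\Sigma'&=\Omega G+\sgn(\theta)\Theta-\sgn(\zeta)Y+\Delta',\label{sumB}
\end{align}
where
\begin{align*}
\Delta&=(W'\setminus\{0\})-W+\sum_{p\in\mathcal P}(W'+A(p))-\sum_{p\in\mathcal P'}(W+A(p)),\\
\Delta'&=(W\setminus\{0\})-W'+\sum_{p\in\mathcal P'}(W+A(p))-\sum_{p\in\mathcal P}(W'+A(p)).
\end{align*}
The signed sizes of $\Delta$ and $\Delta'$ are $P-P'-1$ and $P'-P-1$. By the definitions of $\zeta,\theta$ and by (N1), both $\Sigma$ and $\Sigma'$ have signed size $v-1$.

The term $B_{ij}$ is negative only when $j>i$, and then $\omega_j=1$. So each sum has at most $\tau(u+1)+6\le\Omega$ negative terms. Combine every negative term with its own copy of $G$ to form a complement. Each sum is now a list of subsets of $G$.

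We put the list $\Sigma$ into the form required by Theorem~\ref{pattern}, with subgroups $W$ and $A(N/D)$. Let $T'$ be the half of $W'$ from Lemma~\ref{half}. Split $W'\setminus\{0\}$ into $T',-T'$, and split $W'+A(p)$ into $A(p)$, $A(p)+T'$, $A(p)-T'$. These sets are $\nu$-complementary. Split $G\setminus W$ into the inverse images of a half of $G/W$ and of its negative. Treat $\Sigma'$ in the same way, with $W,W'$ interchanged and with subgroups $W'$ and $W+\sum_{p\in\mathcal P'}A(p)$. These two subgroups have coprime orders.

Each remaining set is a disjoint union of at most three $W$-boxes in $\Sigma$, or $W'$-boxes in $\Sigma'$. Indeed, in a cyclic group, a union of consecutive cosets of a subgroup is a box, and so is its complement. This covers all the sets in the cyclic group $G/W$. In $G/W'\cong\Z_D\times\Z_{N/(DE)}$, the image of $Y$ and its complement are boxes, and a half can be made of two boxes. The complement of a set $\{0\}\times S$ consists of the box of elements with non-zero first coordinate, together with $\{0\}\times S^c$. Here $S$ is a subgroup or an initial segment of a cyclic subgroup, so $S^c$ needs at most two boxes.

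Assign to each set $A(p)$ the variable with which $p$ is marked, and assign $x_0$ to the other complementary sets. In $\Sigma$, each $x_l$ with $l\ge1$ still needs $\lfloor w_l/D\rfloor$ cosets of $W$. Take these from the boxes in succession, row by row, and give the rest to $x_0$. There is enough room, since the complementary sets have total size $O(M)$ and $w_0\ge(v-1)/(u+1)$. Each of the $u$ cuts adds at most three boxes. Do the same in $\Sigma'$, using $E$ and $W'$. Each list now has at most $3(5\Omega+3)+3u+3\Omega\le h$ sets.

Theorem~\ref{pattern} gives two Hermitian complex designs of order $\kappa N_i$ and type $(\mu w_l)$ for each of the six pairs $(i,j)$.

\subsubsection*{Matching the patterns}
Let $X$ be the direct sum of these twelve designs, each of the four designs of order $\kappa N_i$ being taken $\omega_i$ times. We call the summands of order $\kappa N_i$ the \emph{$i$th part}. An index of the $i$th part consists of one of $4\kappa\omega_i$ block numbers and a \emph{point} of $Z_{N_i}$.

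\begin{lemma}
\label{layers}
The non-zero blocks of the $i$th part can be partitioned into the following layers, together with the mirrors of those in (b), (c) and (d):
\begin{itemize}
\item[(a)] $8g\omega_i$ layers with pattern $J-I$, each equal to its own mirror;
\item[(b)] for each $j>i$, $4g\omega_i\omega_j$ layers with pattern $J-[B_{ij}]$;
\item[(c)] for each $j<i$, $4g\omega_i\omega_j$ layers with pattern $[B_{ij}]$;
\item[(d)] layers with pattern $J$, which together with those in (b) number $(4\Omega-4)g\omega_i$.
\end{itemize}
\end{lemma}
\begin{IEEEproof}
Every set in a list has $g$ layers, so layers can be joined according to the way the sets fit together. Each of $Y$, $W'+A(p)$ and $W+A(p)$ occurs in one of \eqref{sumA}, \eqref{sumB}, and its complement occurs in the other. These give layers with pattern $J$.

On $Z_{N_i}$, the matrix $[\Theta]$ is the circulant with support $(N_i/E_i)\Z+D_{ij}D_{ik}Z_{|\theta|/E_i}$. Interchanging $j$ and $k$ leaves this matrix unchanged and changes the sign of $\theta$. So the two terms $\Theta$ also give pattern $J$.

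The inverse image of a half of $G/W$, together with a half of $W$, is a half of $G$. Thus $G\setminus W$ in $\Sigma$ and $W\setminus\{0\}$ in $\Sigma'$ give $2g$ layers whose patterns are halves of $G$. Join each to its mirror to obtain pattern $J-I$. The same applies to $W'$, and to both choices of $j$, which gives (a).

Only the terms $B_{ij}$ are left, and they give (b) and (c). The count in (d) holds because the four sums contain $4\Omega$ copies of $G$, of which four were used for (a).
\end{IEEEproof}

\subsection{STEP 4: Removal of the zeros}
\label{step4}
\begin{example}
If a $d\times d$ block $B$ has exactly one non-zero entry, then every entry of $H_dBH_d$ is that entry or its negative. So a design with one non-zero entry in each block loses all its zeros on multiplication by $I\otimes H_d$ on both sides.
\end{example}
The next lemma extends this to blocks with several non-zero entries, provided that they can be told apart by labels.

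\begin{lemma}
\label{remove}
Let $d,e,\lambda$ be powers of two. Let $\Lambda$ be an $\f_2$-vector space of size $\lambda$, with a linear map $\iota$ satisfying $\iota^2=1$. Let $f:\Z_e\times\Z_e\to\Lambda$ satisfy $f(\beta,\alpha)=\iota f(\alpha,\beta)$.

Let $X'$ be a Hermitian complex design of type $(w_l')$ whose indices are partitioned into $v$ \emph{bundles} of size $d$. Suppose that each index has a \emph{side}, left or right, and a \emph{colour} in $\Z_e$, and that non-zero entries join opposite sides. Give an entry the label $f(\alpha,\beta)$ if its row and column have colours $\alpha,\beta$. Suppose that, for each ordered pair of bundles, the non-zero entries between them have distinct labels.

Then, with $c=e\lambda^e$, there is a Hermitian complex design of order $vdc^2/\lambda$ and type $((dc/\lambda)^2w_l')$.
\end{lemma}
\begin{IEEEproof}
A \emph{signature} is a pair $a=(p,j)$ with $p:\Z_e\to\Lambda$ and $j\in\Z_e$. There are $c$ signatures. For $a=(p,j)$ and $a'=(p',j')$ put
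\[
\psi(a,a')=p(j')+\iota p'(j).
\]
Then $\psi(a',a)=\iota\psi(a,a')$. For fixed $a$, each value of $\psi$ is taken $c/\lambda$ times.

Let $\Gamma$ be the set of tuples $(s,j,y,y')$ with $s,j\in\Z_e$, $y,y':\Z_e\to\Lambda$ and $y'(j)=0$. It has $c^2/\lambda$ elements. An index of $X'\otimes I_\Gamma$ consists of an index of $X'$ and such a tuple. Give it the signature
\[
\begin{array}{lll}
(p,j),&p(t)=y(t+s)+f(\alpha,t+s),&\text{for a left index of colour }\alpha,\\
(p',\beta-s),&p'(t)=y'(t)+\iota y(\beta),&\text{for a right index of colour }\beta.
\end{array}
\]

Fix a left index of colour $\alpha$ and a right index of colour $\beta$. Two signatures $a=(p,j)$ and $a'=(p',j')$ determine first $s=\beta-j'$, then $y$, and then $y'$. The condition $y'(j)=0$ reads
\[
\iota p'(j)=y(\beta)=p(j')+f(\alpha,\beta).
\]
So, as the tuple runs through $\Gamma$, the pair of signatures runs exactly once through the solutions of $\psi(a,a')=f(\alpha,\beta)$. By the symmetry of $\psi$ and $f$, this remains true with the sides reversed. In particular, each index of $X'$ receives each signature $c/\lambda$ times.

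Group the new indices by bundle and signature. Every group has $dc/\lambda$ members. The non-zero entries between two groups, with signatures $a$ and $a'$, correspond to the non-zero entries with label $\psi(a,a')$ between the two bundles. There is at most one. Multiplying on both sides by $I\otimes H_{dc/\lambda}$ gives the required design.
\end{IEEEproof}

\begin{theorem}
\label{herm}
For each $u$ there are a power of two $m$ and a number $v_0$ such that a Hermitian complex design of order $mv$ and type $(mw_0,\dots,mw_u)$ exists whenever $v\ge v_0$ is even, $w_l\ge0$ and $\sum w_l=v-1$.
\end{theorem}
\begin{IEEEproof}
Renumber the variables so that $w_0$ is largest, and take the design $X$ of STEP 3. Its indices have sides, given by the block form in Theorem~\ref{pattern}. We construct bundles and labels.

\emph{Sites.} Put $a_1=N_1-N_2$ and $a_2=N_2-N_3$, so that $a_1\le a_2$. Partition $Z_{N_1}$ into the following \emph{sites}:
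\begin{equation}
\label{sites}
\begin{array}{ll}
\{t,\ a_2+t,\ N_3+t,\ N_2+t\},&0\le t<a_1,\\
\{t,\ N_3+t\},&a_1\le t<a_2,\\
\{t\},&a_1+a_2\le t<N_3.
\end{array}
\end{equation}
For all $i<j$ and $0\le y<N_i-N_j$, the points $y$ and $y+N_j$ lie in one site.

For a site $\xi$, put $\pi_i(\xi)=|\xi\cap Z_{N_i}|$, and call $\pi(\xi)=\sum\omega_i\pi_i(\xi)$ its \emph{mass}. The three lines of \eqref{sites} have masses $4\Omega-3$, $2\Omega-1$ and $\Omega$. The points of $\xi$ carry $4\kappa\pi(\xi)$ indices of $X$.

Cut $Z_{N_1}$ into intervals at the numbers $N_i-N_j$, $2N_j-N_i$ and $N_j$, for all $i<j$. Two sites are of the same \emph{kind} if they have equally many points and corresponding points, in increasing order, lie in the same interval. The number of kinds is bounded.

\emph{Classes.} Fix a row site $\xi$ and a column site $\xi'$. We partition the positions between them that lie in non-zero blocks into \emph{classes}. Each class will contain at most one non-zero entry, and the partition will depend only on the two kinds. For a layer $\mathcal L$ and points $x\in\xi$, $y\in\xi'$, let $\mathcal L(x,y)$ be the set of positions $(x,y)$ in the blocks of $\mathcal L$. It is empty if $x$ or $y$ is outside the range of those blocks.

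For layers of kinds (a) and (d) in Lemma~\ref{layers}, let each non-empty $\mathcal L(x,y)$ be a class.

For $i<j$, match the layers $\mathcal L$ with pattern $J-[B_{ij}]$ in the $i$th part to the equally many layers $\mathcal L'$ with pattern $[B_{ji}]$ in the $j$th part. Put $b=N_j$ and $a=N_i-N_j$, so that $2a\le b$. For $a\le y<b$ and $x<N_i$, let $\mathcal L(x,y)\cup\mathcal L'(x,y)$ be a class. For $y<a$, put $y'=y+b\in\xi'$ and take the classes
\begin{equation}
\label{classes}
\begin{array}{ll}
\mathcal L(x,y)\cup\mathcal L'(x,y)\ \text{ and }\ \mathcal L(x,y'),&x<b-a,\\
\mathcal L(x,y)\ \text{ and }\ \mathcal L(x,y')\cup\mathcal L'(x,y),&b-a\le x<b,\\
\mathcal L(x,y)\cup\mathcal L(x,y'),&b\le x<N_i.
\end{array}
\end{equation}
To check these, note that both patterns are constant on $D_{ij}\times D_{ij}$ blocks and that $D_{ij}$ divides $a$ and $b$. So we may count in units of $D_{ij}$. Then $[B_{ij}]$ and $[B_{ji}]$ are circulants with support $Z_a$ and orders $a+b$ and $b$. For $a\le y<b$, column $y$ of each has its ones in the rows $(y-a,y]$. For $y<a$, the ones lie in the rows
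\[
\begin{array}{ll}
{[0,y]}\cup(y+b,\,a+b)&\text{in column }y\text{ of }[B_{ij}],\\
(y+b-a,\,y+b]&\text{in column }y'\text{ of }[B_{ij}],\\
{[0,y]}\cup(y+b-a,\,b)&\text{in column }y\text{ of }[B_{ji}].
\end{array}
\]
It follows that each of these classes contains exactly one non-zero entry. For the mirror layers, use the transposes of the classes of $(\xi',\xi)$.

Write $\pi_i,\pi_i'$ for $\pi_i(\xi),\pi_i(\xi')$. A matched pair of layers gives one class for each pair of points below $N_i$, except for the pairs in which both points are at least $N_j$. That is, it gives $\pi_i\pi_i'-(\pi_i-\pi_j)(\pi_i'-\pi_j')$ classes. By Lemma~\ref{layers} and Lagrange's identity, the total number of classes is
\begin{equation}
\label{count}
8g\Bigl(\Omega\sum_i\omega_i\pi_i\pi_i'-\sum_{i<j}\omega_i\omega_j(\pi_i-\pi_j)(\pi_i'-\pi_j')\Bigr)=8g\,\pi(\xi)\pi(\xi').
\end{equation}

\emph{Bundles.} Put $R=4\Omega^2$ and $X'=X\otimes H_R$. This is a Hermitian design of type $(R\mu w_l)$. Each site now has $R$ copies, and the classes above apply between any two copies.

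Combine $\Omega$ copies of a site $\xi$ having more than one point with $4\Omega-\pi(\xi)$ one-point sites. This makes a bundle of mass $R$. There are enough one-point sites to use up all the others in this way, because $a_2=O(M)$. The total mass is $Rv$ by (N1), so the remaining one-point sites can be combined $4\Omega$ at a time. We obtain $v$ bundles, each with $d=4\kappa R$ indices.

Order the sites in each bundle, and let the kind of the bundle be the list of their kinds. The colour of an index records the kind of its bundle, the place of its point in the bundle, and its block number. The number of colours is at most a power of two $e$ that depends only on $u$.

\emph{Labels.} By \eqref{count}, there are $\lambda=8gR^2$ classes between any two bundles. We may regard them as sets of pairs of colours. When the two bundles are of the same kind, transposition is an involution on these classes. Its fixed classes are those that come from a layer (a) and have their row and column points in the same place. Their number is $8gR$, whatever the kind.

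Since $8gR$ is a power of two between $\sqrt\lambda$ and $\lambda$, a space $\Lambda$ of size $\lambda$ has a linear involution $\iota$ with exactly $8gR$ fixed vectors, obtained by interchanging suitably many pairs of coordinates. For each kind, choose a bijection from the classes to $\Lambda$ that carries transposition to $\iota$. For two different kinds, choose any bijection in one order and use transposition and $\iota$ in the other. Give label $0$ to pairs of colours in no class. This defines $f$, and the hypotheses of Lemma~\ref{remove} hold.

Put $m=dc^2/\lambda$. As $\lambda=4\kappa\mu R^2=R\mu d$, we have $(dc/\lambda)^2R\mu=m$. So Lemma~\ref{remove} gives order $mv$ and type $(mw_l)$.
\end{IEEEproof}

\subsection{STEP 5: Real designs of arbitrary type}
\label{step5}
It remains to remove the factor $m$ from the type without creating more than a bounded number of zeros per row. We need a Hurwitz--Radon family of signed translations of a binary vector space, of the form used in~\cite[Theorem 2]{DaR}, that commutes with a Hadamard matrix.

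\begin{lemma}
\label{quat}
For each $b\ge1$ there are a power of two $q$, a Hadamard matrix $H$ of order $q$, and $b$ skew-symmetric signed permutation matrices $\Psi_1,\dots,\Psi_b$ that have disjoint patterns, anticommute pairwise, and commute with $H$ and $H^\T$.
\end{lemma}
\begin{IEEEproof}
Use the $2b$-fold tensor power of the real quaternions, with the basis formed from $1,\mathbf i,\mathbf j,\mathbf k$. Let $H$ be right multiplication by $(1+\mathbf i+\mathbf j+\mathbf k)^{\otimes2b}$. Let $\Psi_t$ be left multiplication by
$\mathbf k^{\otimes(2t-2)}\otimes\mathbf i\otimes1\otimes\dots\otimes1$.
It is skew-symmetric because it has an odd number of skew-symmetric factors. For $t<t'$, the factors of $\Psi_t$ and $\Psi_{t'}$ anticommute in place $2t-1$ and commute in all other places. Multiplications by distinct basis elements have disjoint patterns. Finally, left and right multiplications commute.
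\end{IEEEproof}

We can now prove the main result.

\begin{theorem}
\label{main}
For every $u$ there is a power of two $C_u$ such that an $OD(n;s_1,\dots,s_u)$ exists whenever $C_u\mid n$, $s_l\ge0$ and $s_1+\dots+s_u\le n-C_u$.
\end{theorem}
\begin{IEEEproof}
Take $m$ and $v_0$ from Theorem~\ref{herm} for $2u+1$ variables. Take $q$, $H$ and the $\Psi_t$ from Lemma~\ref{quat} with $b=um$. Let $C_u$ be a power of two that is at least $mq\max(2,v_0,uq)$. Then $v=n/(mq)$ is even and at least $v_0$. Write
\[
s_l=mq\,a_l+m\,b_l+c_l,\qquad0\le b_l<q,\quad0\le c_l<m.
\]
We have $\sum a_l\le v-uq$, and so $\sum(a_l+b_l)\le v-1$. Apply Theorem~\ref{herm} with one further variable that makes the sum $v-1$, and set that variable to zero. This gives a Hermitian complex design of order $mv$ in which variables $x_l$ and $x_l'$ have weights $ma_l$ and $mb_l$.

Substitute $y_lH$ for $x_l$, $y_lH^\T$ for $x_l^*$, and $y_lI_q$ for $x_l'$ and its conjugate. These blocks commute. The result is a symmetric matrix $S$ of order $n$, with entries $0,\pm y_l$ and zero diagonal blocks, such that
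\[
S^2=\Bigl(\sum_l(mq\,a_l+m\,b_l)y_l^2\Bigr)I_n.
\]
Choose disjoint sets $T_l\subseteq\{1,\dots,um\}$ with $|T_l|=c_l$, and put
\[
S'=I_{mv}\otimes\sum_l\sum_{t\in T_l}y_l\Psi_t.
\]
Then $S'$ is skew-symmetric, $S'S'^\T=(\sum c_ly_l^2)I_n$, and $S'$ commutes with $S$. Hence $SS'^\T+S'S^\T=0$. The non-zero entries of $S'$ are of the form $\pm y_l$ and lie in the diagonal blocks. Therefore $S+S'$ is an $OD(n;s_1,\dots,s_u)$.
\end{IEEEproof}

\subsection{Summary of the construction}
The number of variables fixes $\tau,\Omega,h,r$ and $\nu$. These fix $\epsilon$, which in turn fixes $L,\kappa,\mu,m,q$ and $C_u$. None of these constants depends on the order or the type. The order and the type enter only through the Fermat numbers, the Turyn numbers, the orders $N_i$ and the sets built from them. Each $N_i$ has large prescribed divisors, but no such divisor is forced on $v=\sum\omega_iN_i$.

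\section{Order-Minimality up to an Additive Constant}
\label{sec3}
Let $n_{\min}(s_1,\dots,s_u)$ be the least order of an orthogonal design of type $(s_1,\dots,s_u)$.

\begin{theorem}
For every type,
\[
s_1+\dots+s_u\le n_{\min}(s_1,\dots,s_u)<s_1+\dots+s_u+2C_u.
\]
\end{theorem}
\begin{IEEEproof}
A row has $\sum s_l$ non-zero entries, which gives the lower bound. For the upper bound, apply Theorem~\ref{main} with the least multiple of $C_u$ that is at least $\sum s_l+C_u$.
\end{IEEEproof}

The dependence on $u$ is unavoidable. By Theorem~\ref{known}(i), the order of a design in $u$ variables is divisible by a power of two that is at least $2^{u/2-1}$. Also, for $u\ge6$, Theorem~\ref{known}(ii) shows that the bound $n-C_u$ in \eqref{claim} cannot be replaced by $n$, however large a power of two divides $n$.

\section{Weighing Matrices}
\label{sec4}
\begin{theorem}
\label{weigh}
There is an absolute constant $t$ such that a $W(n,k)$ exists whenever $2^t\mid n$ and $0\le k\le n-2^t$. It can be chosen skew-symmetric, and it can also be chosen symmetric.
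\end{theorem}
\begin{IEEEproof}
Take $2^t=4C_4$. By Theorem~\ref{main} there is an $OD(n;1,1,1,k)$, which we write as $\sum_{l=1}^4y_lA_l$. Here $A_1,A_2,A_3$ are signed permutation matrices. After multiplication by $A_1^\T$ we may assume that $A_1=I$. Then $A_2,A_3,A_4$ are skew-symmetric and anticommute pairwise. So $A_4$ is a skew-symmetric $W(n,k)$, and $A_2A_3A_4$ is a symmetric $W(n,k)$.
\end{IEEEproof}

\begin{example}
Let $n=2^tp$, where $p$ is an arbitrarily large prime. Theorem~\ref{weigh} gives every weight from $0$ to $2^t(p-1)$, odd weights included. The number of weights that it leaves undecided is $2^t$, independently of $p$.
\end{example}

\section{Discussion}
\label{sec5}
For a fixed number of variables, every type occurs in every order that is divisible by a fixed power of two and leaves a fixed number of zeros in each row. This determines the minimum order of every type up to an additive constant.

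The weighing matrix conjecture itself is not proved in full. Theorem~\ref{weigh} says nothing about orders that are divisible by $4$ but not by $2^t$, or about the $2^t$ largest weights. In particular, it does not give the weight $n-1$ of a conference matrix. The constant $C_u$ produced by the proof is very large, mainly because of Lemma~\ref{remove}, and we have not tried to reduce it. We do not know whether $C_u=2^{O(u)}$ is possible, which is the size suggested by the Hurwitz--Radon bound.

\appendices
\section{Proof of Lemma~\ref{turyn}}
Let $L\ge3$, and let $Q$ be four times the product of the odd primes up to $L$. Let $r_3(N)$ count the ordered representations of $N$ as a sum of three primes congruent to $1$ modulo $Q$. Vinogradov's theorem in arithmetic progressions~\cite{Ayo} states that, for fixed $Q$ and $N\equiv3\pmod Q$ tending to infinity,
\[
r_3(N)=(\mathfrak S+o(1))\frac{Q}{\varphi(Q)^3}\,\frac{N^2}{2\log^3N},\qquad
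\mathfrak S=\prod_{\ell\mid N,\ \ell\nmid Q}\Bigl(1-\frac1{(\ell-1)^2}\Bigr)\prod_{\ell\nmid NQ}\Bigl(1+\frac1{(\ell-1)^3}\Bigr).
\]
Since $Q$ is even, $\frac12\le\mathfrak S\le2$. Below, the implied constants are absolute, and $w$ is large in terms of $Q$.

Using fewer than $Q$ summands equal to $1$, we may assume that $w\equiv4\pmod Q$. Put $N=2w-4$. Choose uniformly at random a representation $N=q_1+\dots+q_4$ by primes congruent to $1$ modulo $Q$. The numbers $p_i=(q_i+1)/2$ are Turyn numbers, their sum is $w$, and they have no prime factor up to $L$.

Summing $r_3(N-q)$ over the primes $q\le N/2$ with $q\equiv1\pmod Q$ shows that there are $\gg QN^3/(\varphi(Q)\log N)^4$ representations. Therefore, for each $i$ and $q$,
\[
\Pr(q_i=q)\ll\varphi(Q)\log N/N.
\]
Let $\ell>L$ be prime. If $\ell\le\sqrt N$, the Brun--Titchmarsh inequality bounds the number of admissible primes $q\le N$ with $\ell\mid q+1$ by $O(N/(\ell\varphi(Q)\log N))$. If $\ell>\sqrt N$, their number is at most $(N+1)/\ell$, and $\varphi(Q)\le\log N\le2\log\ell$. In both cases,
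\[
\Pr(\ell\mid p_i)\ll(\log\ell)^2/\ell.
\]
With $b=p_1p_2p_3p_4$, it follows that
\[
\Pr(\gcd(a,b)>1)\ll\sigma(a),\qquad
\mathbb E\,\sigma(b)\ll\sum_{\ell>L}\frac{(\log\ell)^4}{\ell^2}.
\]
Choose the absolute constant $\delta$ so that the first probability is less than $\frac12$ when $\sigma(a)\le\delta$. Then choose $L=L(\eta)$ so that the expectation is less than $\eta/2$. By Markov's inequality, some representation has both required properties. The remaining values of $w$ are bounded in terms of $\eta$, and are written as sums of ones. \hfill$\blacksquare$

\end{document}
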